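\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[plain]{fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newenvironment{proofclaim}{\noindent{\it Proof of claim. }}{\strut\hfill$\lozenge$\vspace{2ex}}
\DeclareMathOperator{\unvd}{unvd}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}

\title{Oriented hypercubes in tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The oriented hypercube $\vec Q_d$ has the subsets of $\{1,\dots,d\}$ as vertices, and an arc from each set to each of its one-element extensions. Brada\v{c}, Morawski, Sudakov and Wigderson proved that $O(d^3\,17^d)$ vertices force a tournament to contain $\vec Q_d$. We show that $2^{d+O(d^{11/12}\log d)}$ vertices suffice. The exponential growth rate of the oriented Ramsey number of the hypercube is therefore exactly $2$, and the oriented analogue of the Burr--Erd\H{o}s hypercube conjecture holds up to a factor $2^{o(d)}$. The same bound holds for every graded orientation of the hypercube.
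\end{abstract}

\section{Introduction}

The {\bf unavoidability} $\unvd(D)$ of an acyclic digraph $D$, also called its oriented Ramsey number, is the least $N$ such that all tournaments on $N$ vertices have $D$ as a subdigraph. The trivial lower bound $|V(D)|$ has the right order of magnitude for oriented trees~\cite{HT91}, for fixed powers of directed paths~\cite{powers} and, by a theorem of Aboulker, Havet, Lochet, Lopes, Picasarri-Arrieta and Rambaud~\cite{AHLLPR}, for fixed blow-ups of oriented trees. Bounded degree alone is not enough for this, as shown by Fox, He and Wigderson~\cite{FHW}.

A digraph is {\bf graded} if its vertex set is partitioned into {\bf layers} $L_0,L_1,\dots$ so that every arc goes from some $L_i$ to $L_{i+1}$. Brada\v{c}, Morawski, Sudakov and Wigderson~\cite{BMSW} (see also~\cite{MW}) proved that a graded digraph with $n$ vertices and maximum degree $\Delta$ has unavoidability at most $10^9\Delta^32^{4\Delta}n$. They also showed that a factor exponential in $\Delta$ is needed in general.

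The basic example of unbounded degree is the {\bf oriented hypercube} $\vec Q_d$. Its vertices are the subsets of $[d]$, its arcs go from $S$ to $S\cup\{i\}$ for $i\notin S$, and its underlying graph is the hypercube $Q_d$. To our knowledge, the best upper bound so far is the following.

\begin{theorem}[Brada\v{c}, Morawski, Sudakov and Wigderson~\cite{BMSW}]\label{thm:17}
$\unvd(\vec Q_d)=O(d^3\,17^d)$.
\end{theorem}

For undirected graphs, Burr and Erd\H{o}s~\cite{BE} conjectured in 1975 that the two-colour Ramsey number of $Q_d$ is $O(2^d)$. Conlon, Fox and Sudakov~\cite{CFS} obtained $O(4^d)$, Tikhomirov~\cite{Tik} lowered the base slightly, and a recent preprint of OpenAI~\cite{OAI} proves the conjecture. These results do not bound $\unvd(\vec Q_d)$. They give a cube whose arcs all go in the same direction along a given ordering of the tournament, but the resulting acyclic orientation of $Q_d$ may be arbitrary. The oriented counterpart was proposed by Morawski and Wigderson.

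\begin{conjecture}[Morawski and Wigderson~\cite{MW}]\label{conj:linear}
$\unvd(\vec Q_d)=O(2^d)$.
\end{conjecture}

The gap between Theorem~\ref{thm:17} and Conjecture~\ref{conj:linear} is exponential, which leaves the following question.

\begin{problem}\label{pb:rate}
What is the exponential growth rate of $\unvd(\vec Q_d)$?
\end{problem}

\subsection*{Our results}

We solve Problem~\ref{pb:rate}. Logarithms are in base $2$ throughout.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following holds for all large $d$. If $D$ is a graded digraph with at most $d^2$ layers whose underlying graph is a subgraph of $Q_d$, then
\[ \unvd(D)\leq 2^{\,d+Cd^{11/12}\log d}. \]
\end{theorem}

\begin{corollary}
$\unvd(\vec Q_d)=2^{d+o(d)}$, and the same holds for every graded orientation of $Q_d$.
\end{corollary}

We do not prove Conjecture~\ref{conj:linear} itself, since a subexponential factor remains.

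The usual embedding arguments give each vertex a candidate set of density about $2^{-\Delta}$, and ask this set to be larger than $n$ in case many vertices have the same candidates. This leads to the product $2^\Delta n$. For digraphs with the following property, we essentially replace the product by the sum $2^\Delta+n$.

Let $W$ be one side of a bipartite graph. An {\bf $m$-clustering} of $W$ is a partition of $W$ into sets of size at most $2^m$, called {\bf cells}, such that every vertex of the other side has neighbours in at most $m$ cells. In Section~\ref{sec:clustering}, we show that each side of $Q_d$ has an $m$-clustering with $m=o(d)$. In Section~\ref{sec:embedding}, we embed a clustered graph by making an independent random choice for each cell, so that only nearby vertices compete for the same candidates. As a first application, we obtain a density result.

\begin{theorem}\label{thm:density}
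There is a constant $C$ such that, for all large $d$ and all $0<p\leq\frac12$, every bipartite graph of density at least $p$ whose two sides have size at least $p^{-d-Cd^{5/6}\log d}$ contains $Q_d$.
\end{theorem}

In particular, the $k$-colour Ramsey number of $Q_d$ is at most $k^{d+o(d)}$ for $k\geq2$. The general density theorem of Fox and Sudakov~\cite{FS09} gives $(2k)^{d+o(d)}$.

Tournaments are treated in Section~\ref{sec:tournaments}, where we follow the strategy of~\cite{AHLLPR}.\begin{itemize}
\item As in their theorem on blow-ups, we cut a median order into equal intervals and use a K\H{o}v\'ari--S\'os--Tur\'an count to pass from density almost $\frac12$ to large common neighbourhoods. This combination goes back to~\cite{powers}, and it is also used, with dependent random choice, in~\cite{BMSW}.
\item As in their theorem on extensions, we count the copies of an auxiliary digraph, fix every second block of one copy, and embed into the sets left between the fixed blocks.
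\end{itemize}
The additional difficulty is that each arc may cost only a factor $2+o(1)$, even after all the other adjacencies of a vertex have been imposed.

We borrow four other ideas. The clustering is a random ball carving in the style of~\cite{AP,CKR}. Lemma~\ref{lem:kst} is a form of dependent random choice~\cite{FS11}. Property~\ref{P2} below is the spreadness condition of~\cite{KLM}. Resampling a planted object from its posterior law is a device that appears, for instance, in~\cite{MNSZ}. We use nothing from~\cite{OAI} and have not compared our method with that proof, so the two may have ingredients in common.

A natural next step towards Conjecture~\ref{conj:linear} is the following.

\begin{problem}
Is $\unvd(\vec Q_d)\leq d^{O(1)}2^d$?
\end{problem}

\section{Preliminaries}

\subsection{Notation and the Local Lemma}

Tuples of vertices may have repeated entries. In a graph $G$, for a set $X$ of vertices and a tuple $Z$, we write $X(Z)$ for the set of vertices of $X$ adjacent to all entries of $Z$. If $z$ is a coordinate of $Z$, then $Z-z$ is the tuple obtained by deleting that one coordinate. A pair of tuples $(Y,Z)$ is {\bf complete} if every entry of $Y$ is adjacent to every entry of $Z$.

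We use the general Lov\'asz Local Lemma~\cite[Lemma~5.1.1]{AS} in the following form, obtained by giving each event $E$ the weight $2\Pr[E]$.

\begin{lemma}[Local Lemma]\label{lem:LLL}
Consider independent random variables and finitely many events, each determined by some of these variables. Suppose that, for each event $E$, the events sharing a variable with $E$ (including $E$) have total probability at most $\frac14$. Then with positive probability none of the events occurs.
\end{lemma}

\subsection{Median order}

An ordering $v_1,\dots,v_N$ of a tournament is a {\bf median order} if it maximises the number of arcs $v_iv_j$ with $i<j$; see~\cite{HT00}. For $i<j$, at least half of $v_i,\dots,v_{j-1}$ then dominate $v_j$, since otherwise moving $v_j$ just before $v_i$ would increase that number. The next lemma is a version of the step by which~\cite{AHLLPR} moves between intervals.

\begin{lemma}\label{lem:step}
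Let $t\geq2$ be an integer and $\epsilon=1/t$. Let $I_0,\dots,I_t$ be consecutive intervals of a median order, each with $\ell$ vertices, and let $\emptyset\neq S\subseteq I_t$. Then, for some $a<t$, at least $\epsilon\ell/2$ vertices of $I_a$ each dominate at least $(\frac12-\epsilon)|S|$ vertices of $S$.
\end{lemma}

\begin{proof}
Let $v\in S$ have $x<\ell$ predecessors in $I_t$. Then $v$ has at least $\frac12(t\ell+x)-x\geq(\frac12-\frac\epsilon2)t\ell$ in-neighbours in $I_0\cup\dots\cup I_{t-1}$. Hence, for some $a<t$, the arcs from $I_a$ to $S$ have density at least $\frac12-\frac\epsilon2$. If a proportion $\theta$ of $I_a$ has the required property, this density is at most $\theta+\frac12-\epsilon$. So $\theta\geq\epsilon/2$.
\end{proof}

\subsection{A K\H{o}v\'ari--S\'os--Tur\'an count}

Besides bounding a common neighbourhood from below, the following double count bounds the factor by which a single vertex shrinks it.

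\begin{lemma}\label{lem:kst}
Let $B,S_1,\dots,S_s$ be nonempty sets of vertices of a graph, and let $b\geq1$ and $m\geq2$ be integers. Suppose that a proportion $\Omega>0$ of the pairs in $B^b\times(S_1^m\times\dots\times S_s^m)$ are complete, and let $(Y,Z)$ be a uniformly random complete pair. Then, for all $\theta,\lambda>0$:
\begin{enumerate}[label=$(\roman*)$]
\item $\Pr\big[\,|B(Z)|<\theta|B|\,\big]\leq\theta^b/\Omega$;
\item for each coordinate $z$ of the block $S_l^m$,
\[ \Pr\big[\,|B(Z-z)|>\lambda|B(Z)|\,\big]\leq\lambda^{-b}\,\E\left[\frac{|S_l|}{|S_l(Y)|}\right]. \]
\end{enumerate}
\end{lemma}

\begin{proof}
A tuple $Z$ lies in exactly $|B(Z)|^b$ complete pairs, which gives $(i)$. It also shows that the number of complete pairs with $|B(Z-z)|>\lambda|B(Z)|$ is at most
\[ \lambda^{-b}\sum_Z|B(Z-z)|^b=\lambda^{-b}\sum_Y|S_l|\,|S_l(Y)|^{m-1}\prod_{l'\neq l}|S_{l'}(Y)|^m, \]
where the equality counts in two ways the pairs for which $(Y,Z-z)$ is complete. A tuple $Y$ lies in $\prod_{l'}|S_{l'}(Y)|^m$ complete pairs. As $m\geq2$, those lying in none contribute $0$ to the last sum. Dividing by the number of complete pairs gives $(ii)$.
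\end{proof}

\section{Clusterings of hypercubes}\label{sec:clustering}

The only property of the hypercube that we need, apart from its order and its degree, is the following.

\begin{lemma}\label{lem:clustering}
For all large $d$, each side of $Q_d$ has an $m$-clustering with $m=\lceil 2d^{2/3}\log d\rceil$.
\end{lemma}

\begin{proof}
Let $W$ be a side of $Q_d$, and set $r=\lceil d^{2/3}\rceil$ and $s=2r$. Let $c_1,c_2,\dots$ be independent uniformly random vertices of $Q_d$. For $w\in W$, let $f(w)$ be the first term of this sequence at distance exactly $r$ from $w$; it exists almost surely. The cells are the nonempty fibres of $f$. Each has size at most $\binom dr\leq2^m$.

Fix a vertex $u\notin W$. Call a term of the sequence {\bf relevant} if it is at distance $r-1$ or $r+1$ from $u$. The relevant terms are independent and uniformly distributed over such vertices. Say that a vertex $c$ {\bf serves} $i\in[d]$ if it is at distance $r$ from $u\triangle\{i\}$. A term that serves some $i$ is relevant.

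A relevant term $u\triangle R$ serves the elements of $R$ if $|R|=r+1$, and those of $[d]\setminus R$ if $|R|=r-1$. Conditionally on $|R|$, it therefore serves a uniformly random subset of $[d]$ of a fixed size, which is at least $r$. So it serves no element of a given $s$-set with probability at most $(1-s/d)^r\leq e^{-rs/d}$. Hence the probability that the first $s$ relevant terms leave $s$ or more elements unserved is at most
\[ 2^de^{-rs^2/d}\leq2^de^{-4d}<2^{-d}. \]
We may thus fix a sequence for which this happens for no $u$.

If $i$ is served by one of the first $s$ relevant terms, then $f(u\triangle\{i\})$ is one of these terms. So $f$ takes at most $2s\leq m$ values on the neighbourhood of $u$.
\end{proof}

\section{Embeddings of clustered graphs}\label{sec:embedding}

We first describe a structure in the host graph that accommodates clustered graphs. We then find it in dense bipartite graphs, which is a simple model for the argument of Section~\ref{sec:tournaments}.

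Let $m\geq2$ be an integer and let $\lambda,M\geq1$. In a graph $G$, a tuple $Z$ is {\bf $(\lambda,M)$-good} for a set $X$ if
\[ |X(Z)|\geq M\qquad\text{and}\qquad|X(Z-z)|\leq\lambda|X(Z)|\ \text{ for every coordinate $z$ of $Z$.} \]
An {\bf $(m,\lambda,M)$-scaffold} in $G$ is a sequence $X_0,\dots,X_{2h}$ of sets of vertices such that:
\begin{itemize}
\item each set of even index has size at least $M$ and is disjoint from all sets of odd index;
\item for each odd $i$, all but a proportion at most $2^{-10m}$ of the tuples in $X_{i-1}^m\times X_{i+1}^m$ are $(\lambda,M)$-good for $X_i$.
\end{itemize}

\begin{lemma}\label{lem:embed}
Let $H$ be a graph with $n$ vertices and maximum degree $\Delta\leq2^m$. Let $L_0,\dots,L_{2h}$ be a partition of $V(H)$ into possibly empty sets such that every edge joins two consecutive sets, and suppose that $W=L_0\cup L_2\cup\dots\cup L_{2h}$ has an $m$-clustering. If a graph $G$ has an $(m,\lambda,M)$-scaffold $X_0,\dots,X_{2h}$ with
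\[ M\geq2^{20m}(n+\lambda^\Delta), \]
then there is an embedding $\phi$ of $H$ in $G$ with $\phi(L_i)\subseteq X_i$ for all $i$.
\end{lemma}

\begin{proof}
Let $U=V(H)\setminus W$, and write $X_v=X_i$ for $v\in L_i$. Split each cell according to the sets $L_j$. A vertex of $U\cap L_i$ then has neighbours in at most $m$ cells of $L_{i-1}$ and at most $m$ cells of $L_{i+1}$.

We use the following independent random variables. Each cell $c\subseteq L_j$ has an {\bf anchor} $z_c$, uniform in $X_j$. Each vertex $v$ of $H$ has a private source of randomness $\xi_v$. The random map $\phi$ is defined in two rounds.

\begin{description}
\item[Round 1.] Let $u\in U\cap L_i$. Form a tuple $Z_u\in X_{i-1}^m\times X_{i+1}^m$ as follows. The anchor of each cell meeting $N_H(u)$ occupies one prescribed coordinate, and $\xi_u$ fills the other coordinates independently and uniformly. Thus $Z_u$ is uniform. If $Z_u$ is $(\lambda,M)$-good for $X_u$, use further randomness from $\xi_u$ to choose $\phi(u)$ uniformly in $X_u(Z_u)$. Otherwise set $\phi(u)=\ast$.

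\item[Round 2.] Let $w\in W$ lie in the cell $c$. Let $O_w=(Z_u-z_c)_{u\in N_H(w)}$ and $\Phi_w=(\phi(u))_{u\in N_H(w)}$. Use $\xi_w$ to draw $\phi(w)$ from the conditional law of $z_c$ given $(O_w,\Phi_w)$.
\end{description}

The pairs $(\Phi_w,\phi(w))$ and $(\Phi_w,z_c)$ have the same law. Hence $\phi(w)$ is uniform in $X_w$, and almost surely it is adjacent to $\phi(u)$ for every $u\in N_H(w)$ with $\phi(u)\neq\ast$. It remains to avoid the symbol $\ast$ and to make $\phi$ injective.

The value $\phi(v)$ is determined by the set $\Gamma(v)$ consisting of the private sources, and the anchors of the cells, of the vertices at distance at most $2$ from $v$. We have $|\Gamma(v)|\leq2(\Delta^2+1)\leq2^{3m}$, and each variable lies in $\Gamma(v)$ for at most $2^m(\Delta^2+1)\leq2^{4m}$ vertices $v$. Call $v$ and $v'$ {\bf close} if $\Gamma(v)\cap\Gamma(v')\neq\emptyset$. Each vertex is close to at most $K=2^{7m}$ vertices, itself included.

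Consider the following bad events.
\begin{enumerate}[label=$(\alph*)$]
\item For $u\in U$: $\phi(u)=\ast$. This has probability at most $2^{-10m}$.
\item For distinct $u,u'\in U$: $\phi(u)=\phi(u')\neq\ast$. Conditioning on $Z_u$ and $\phi(u')$ shows that this has probability at most $1/M$.
\item For distinct $w,w'\in W$: $\phi(w)=\phi(w')$, and neither $\Phi_w$ nor $\Phi_{w'}$ contains $\ast$. If $w$ and $w'$ are not close, then $\phi(w)$ and $\phi(w')$ are independent, so this has probability at most $1/M$.
\end{enumerate}

\begin{claim}
Every event of type $(c)$ has probability at most $\lambda^\Delta/M$.
\end{claim}

\begin{proofclaim}
Let $c$ be the cell of $w$. The value $\phi(w')$ does not depend on $\xi_w$. So, given all variables except $\xi_w$, the probability that $\phi(w)=\phi(w')$ is at most the largest atom of the law of $z_c$ given $(O_w,\Phi_w)$.

Condition on $O_w$ for the rest of the proof; the anchor $z_c$ is still uniform in $X_w$. Averaging over $\Phi_w$, the probability of the event is at most
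\begin{equation}\label{eq:atoms}
\sum_x\max_z\Pr[z_c=z,\ \Phi_w=x]=\frac1{|X_w|}\sum_x\max_z\Pr[\Phi_w=x\mid z_c=z],
\end{equation}
where $x=(x_u)_{u\in N_H(w)}$ ranges over the tuples without $\ast$.

The sets $B_u=X_u(Z_u-z_c)$ are determined by $O_w$. Given $z_c=z$, the values $\phi(u)$ are independent. A term $\Pr[\Phi_w=x\mid z_c=z]$ vanishes unless every $Z_u$ is good and $x_u\in X_u(Z_u)\subseteq B_u$. In that case it equals
\[ \prod_u\frac1{|X_u(Z_u)|}\leq\lambda^\Delta\prod_u\frac1{|B_u|}. \]
Only the tuples $x\in\prod_uB_u$ contribute to~\eqref{eq:atoms}, which is therefore at most $\lambda^\Delta/|X_w|$.
\end{proofclaim}

The bad events indexed by a given vertex thus have total probability at most
\[ 2^{-10m}+\frac{n+K\lambda^\Delta}M\leq2\cdot2^{-10m}. \]
Each bad event is determined by the sets $\Gamma(v)$ of the at most two vertices indexing it. So the bad events sharing a variable with it have total probability at most $2K\cdot2\cdot2^{-10m}\leq\frac14$. By Lemma~\ref{lem:LLL}, with positive probability no bad event occurs. Then $\phi$ is injective on $U$ and on $W$, and $\phi(U)\cap\phi(W)=\emptyset$ by the definition of a scaffold. Hence $\phi$ is an embedding.
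\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $A$ and $B$ be the sides of the graph, both of size at least $N$. Take $m$ from Lemma~\ref{lem:clustering}, and set $t=\lceil d^{1/6}\rceil$, $b=20mt$ and $\lambda=2^{1/t}/p$. We apply Lemma~\ref{lem:kst} with $S_1=S_2=A$.

Let $\alpha=|A(Y)|/|A|$, and let $\E_0$ denote expectation over a uniform $Y\in B^b$. By convexity, $\E_0[\alpha]\geq p^b$, and so $\Omega=\E_0[\alpha^{2m}]\geq p^{2mb}$. For a uniformly random complete pair $(Y,Z)$, H\"older's inequality gives
\[ \E[1/\alpha]=\E_0[\alpha^{2m-1}]/\Omega\leq\Omega^{-1/(2m)}\leq p^{-b}. \]
Set $M=p^bN/2$. By Lemma~\ref{lem:kst} with $\theta=p^{2m}/2$, the tuple $Z$ fails to be $(\lambda,M)$-good for $B$ with probability at most $2^{-b}+2m2^{-b/t}\leq(2m+1)2^{-20m}$.

Given $Y$, the tuple $Z$ is uniform in $A(Y)^{2m}$. By Markov's inequality, the probability that more than a proportion $2^{-10m}$ of $A(Y)^{2m}$ is not good is less than $\frac12$, and the probability that $|A(Y)|<M$ is at most $\frac12$. So $A(Y),B,A(Y)$ is an $(m,\lambda,M)$-scaffold for some $Y$.

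Apply Lemma~\ref{lem:embed}, taking the two sides of $Q_d$ for $L_0$ and $L_1$, and $L_2=\emptyset$. As $p\leq\frac12$, its hypothesis holds once $N\geq p^{-(d+b+20m+2+d/t)}$. This exponent is $d+O(d^{5/6}\log d)$.
\end{proof}

\section{Graded digraphs in tournaments}\label{sec:tournaments}

We now find a scaffold with $\lambda$ close to $2$ along a median order. The first step produces a sequence of sets in which no density can be substantially increased by passing to large subsets.

\begin{lemma}\label{lem:chain}
Let $t\geq4$ and $h,\ell\geq1$ be integers, let $\epsilon=1/t$, and let $0<\rho\leq\frac12$. Every tournament on at least $(2ht+1)\ell$ vertices has disjoint sets $V_0,\dots,V_{2h}$, each of size at least $(\epsilon\rho)^{t^2}\ell$, and numbers $p_0,\dots,p_{2h-1}\in[\frac12-\epsilon,1]$ such that, for all $i<2h$:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} every vertex of $V_i$ dominates at least $p_i|V_{i+1}|$ vertices of $V_{i+1}$;
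\item\label{P2} if $S\subseteq V_i$ and $S'\subseteq V_{i+1}$ satisfy $|S|\geq\rho|V_i|$ and $|S'|\geq\rho|V_{i+1}|$, then there are at most $(p_i+2\epsilon)|S||S'|$ arcs from $S$ to $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_0,\dots,I_{2ht}$ be consecutive intervals of a median order, each with $\ell$ vertices, and set $\sigma=\epsilon\rho$. A {\bf chain} consists of sets $V_i\subseteq I_{a_i}$ for $0\leq i\leq2h$ and nonnegative integers $e_0,\dots,e_{2h-1}$ such that:
\begin{itemize}
\item $a_{2h}=2ht$, and $a_{i+1}-t\leq a_i<a_{i+1}$ for all $i<2h$;
\item \ref{P1} holds with $p_i=\frac12-\epsilon+e_i\epsilon$;
\item $|V_i|\geq\sigma^{1+te_i+e_{i-1}}\ell$ for all $i$, where $e_{-1}=e_{2h}=0$.
\end{itemize}
Since $p_i\leq1$, we have $e_i\leq t-1$. Hence all sets of a chain have size at least $\sigma^{t^2}\ell$.

Starting from $V_{2h}=I_{2ht}$ and applying Lemma~\ref{lem:step} repeatedly, we get a chain with all $e_i=0$. Choose a chain for which $(e_{2h-1},\dots,e_0)$ is lexicographically largest.

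Suppose that~\ref{P2} fails for $i$, $S$ and $S'$. Then the set $S^\star$ of vertices of $S$ that dominate at least $(p_i+\epsilon)|S'|$ vertices of $S'$ has size at least $\epsilon|S|$. Replace $V_{i+1}$ by $S'$, $V_i$ by $S^\star$, and $e_i$ by $e_i+1$. Rebuild $V_{i-1},\dots,V_0$ with Lemma~\ref{lem:step}, and reset $e_{i-1},\dots,e_0$ to $0$. Property~\ref{P1} still holds for every index. In terms of the old values,
\[ |S'|\geq\sigma^{1+te_{i+1}+(e_i+1)}\ell\qquad\text{and}\qquad|S^\star|\geq\sigma^{2+te_i+e_{i-1}}\ell\geq\sigma^{1+t(e_i+1)}\ell. \]
We have obtained a lexicographically larger chain, a contradiction.
\end{proof}

Each even set of a scaffold has to work with both of its neighbours, so we cannot treat the odd indices one after another. Instead, we choose a whole blow-up of a directed path uniformly at random and apply Lemma~\ref{lem:kst} to its conditional laws.

\begin{lemma}\label{lem:scaffold}
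Let $t,m,h$ be integers with $10^4\leq t\leq m$ and $1\leq h\leq2^m$. Let $T$ be a tournament on $N\geq2^{100mt^3}$ vertices. There are disjoint sets $V_0,\dots,V_{2h}\subseteq V(T)$ with the following property. The graph $G$ whose edges are the arcs going from $V_i$ to $V_{i+1}$, for $i<2h$, has an $(m,\lambda,M)$-scaffold $X_0,\dots,X_{2h}$ with $X_i\subseteq V_i$ for all $i$, where
\[ \lambda=2^{1+1000/t}\qquad\text{and}\qquad M=2^{-100mt^3}N. \]
\end{lemma}

\begin{proof}
Set
\[ \epsilon=1/t,\qquad b=20mt,\qquad\tau=2^{-2b},\qquad\rho=2^{-4b},\qquad\kappa=2^{1+999\epsilon}\leq2^{1.1}. \]
Apply Lemma~\ref{lem:chain} with $\ell=\lfloor N/(2ht+1)\rfloor\geq2^{-3m}N$. Since $80mt+t^2(m+80mt)+3m\leq100mt^3$, we have $\rho|V_i|\geq M$ for all $i$. From now on adjacency refers to $G$. For $|i-j|=1$, write $p_{ij}=p_{\min(i,j)}$, and note that $p_{ij}\geq0.49$.

Let $|i-j|=1$, and let $S\subseteq V_j$ have size at least $\rho|V_j|$. For a uniform $x\in V_i$, put $\delta_S(x)=|S(x)|/|S|$. By~\ref{P2},
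\begin{equation}\label{eq:high}
\Pr[\delta_S(x)>p_{ij}+2\epsilon]\leq\rho.
\end{equation}
If moreover $\E[\delta_S]\geq p_{ij}-a\epsilon$ for some $a\geq0$, then the positive part of $p_{ij}+2\epsilon-\delta_S$ has mean at most $(a+2)\epsilon+\rho\leq(a+3)\epsilon$. So, for every $k>0$,
\begin{equation}\label{eq:low}
\Pr[\delta_S(x)<p_{ij}+2\epsilon-k(a+3)\epsilon]\leq1/k.
\end{equation}

Set $U_0=V_0$. For even $j>0$, let $U_j$ be the set of vertices of $V_j$ with at least $(p_{j-1}-4\epsilon)|V_{j-1}|$ neighbours in $V_{j-1}$. By~\ref{P1} and~\eqref{eq:low}, applied with $S=V_{j-1}$, $a=0$ and $k=2$, we have $|U_j|\geq|V_j|/2$. Each vertex of $U_j$ has at least $(p_{ij}-4\epsilon)|V_i|$ neighbours in $V_i$, for $i=j\pm1$. So~\eqref{eq:low} with $a=4$ and $k=8$ gives
\begin{equation}\label{eq:most}
\Pr[\delta_S(x)<p_{ij}-54\epsilon]\leq\tfrac18\qquad\text{whenever $S\subseteq U_j$ and $|S|\geq\rho|V_j|$.}
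\end{equation}

\begin{claim}\label{claim:moment}
Let $i$ be odd. For $1\leq l\leq4$, let $j_l\in\{i-1,i+1\}$, and let $S_l\subseteq U_{j_l}$ have size at least $\tau|V_{j_l}|$. In the setting of Lemma~\ref{lem:kst} with $B=V_i$, we have $\Omega\geq2^{-5mb}$, and $\E\big[|S_l|/|S_l(Y)|\big]\leq\kappa^b$ for each $l$.
\end{claim}

\begin{proofclaim}
Put $q_l=p_{ij_l}$, $\alpha_l=|S_l(Y)|/|S_l|$ and $\Pi=\alpha_1\alpha_2\alpha_3\alpha_4$. Let $\E_0$ denote expectation over a uniform $Y\in V_i^b$, so that $\Omega=\E_0[\Pi^m]$.

We first bound $\Omega$ from below. By~\eqref{eq:most}, the set $V'$ of vertices $x\in V_i$ with $\delta_{S_l}(x)\geq q_l-54\epsilon$ for all $l$ has size at least $|V_i|/2$. For independent uniform $z_l\in S_l$, convexity gives
\[ \E_0[\Pi\mid Y\in(V')^b]=\E\left[\left(\frac{|V'(z_1,z_2,z_3,z_4)|}{|V'|}\right)^b\right]\geq\left(\frac1{|V'|}\sum_{x\in V'}\prod_l\delta_{S_l}(x)\right)^b\geq\prod_l(q_l-54\epsilon)^b. \]
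A uniform $Y$ lies in $(V')^b$ with probability at least $2^{-b}$. Using convexity again, together with $1/m\leq\epsilon$ and $q_l-54\epsilon\geq2^{-222\epsilon}q_l$, we get
\begin{equation}\label{eq:omega}
\Omega^{1/m}\geq2^{-b/m}\prod_l(q_l-54\epsilon)^b\geq2^{-900\epsilon b}\prod_lq_l^b\geq2^{-5b}.
\end{equation}

Next we bound a high moment of $\alpha_l$. Expose a uniform $Y=(y_1,\dots,y_b)$ one entry at a time, and let $S^s=S_l(y_1,\dots,y_s)$. Call step $s$ {\bf high} if $|S^{s-1}|\geq\rho|V_{j_l}|$ and $|S^s|>(q_l+2\epsilon)|S^{s-1}|$. By~\eqref{eq:high}, each step is high with conditional probability at most $\rho$. So the probability of at least $\epsilon b=20m$ high steps is at most $2^b\rho^{20m}\leq q_l^{3mb}$.

Suppose that fewer than $\epsilon b$ steps are high. If some $S^s$ has size less than $\rho|V_{j_l}|$, then $\alpha_l<\rho/\tau\leq q_l^b$. Otherwise, each high step multiplies the size by at most $1\leq4q_l$, and each other step by at most $q_l+2\epsilon\leq2^{6\epsilon}q_l$. In both cases $\alpha_l\leq2^{8\epsilon b}q_l^b$. As $\alpha_l\leq1$ always, it follows that
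\begin{equation}\label{eq:moment}
\E_0[\alpha_l^{3m}]^{1/(3m)}\leq2^{9\epsilon b}q_l^b.
\end{equation}

In a uniformly random complete pair, $Y$ has density $\Pi^m/\Omega$ with respect to the uniform law. By H\"older's inequality, \eqref{eq:omega} and~\eqref{eq:moment},
\[ \E[1/\alpha_1]=\frac{\E_0[\Pi^{m-1}\alpha_2\alpha_3\alpha_4]}\Omega\leq\Omega^{-1/m}\prod_{l=2}^4\E_0[\alpha_l^{3m}]^{1/(3m)}\leq2^{927\epsilon b}q_1^{-b}\leq\kappa^b, \]
since $1/q_1\leq2^{1+4\epsilon}$. The other indices are symmetric.
\end{proofclaim}

For odd $i$, call $Y\in V_i^b$ {\bf admissible} if $|U_j(Y)|\geq\tau|V_j|$ for both $j\in\{i-1,i+1\}$. Suppose that $S_3=U_{i-1}$ and $S_4=U_{i+1}$ in Claim~\ref{claim:moment}. As $|U_j|\geq|V_j|/2$, Markov's inequality gives
\begin{equation}\label{eq:adm}
\Pr[\,Y\text{ is admissible}\,]\geq1-2\cdot2\tau\kappa^b\geq\tfrac12.
\end{equation}

A {\bf configuration} consists of a tuple $Z_j\in U_j^m$ for each even $j$ and, for each odd $i$, of an admissible $Y_i\in V_i^b$ and a tuple $R_i\in U_{i-1}^m\times U_{i+1}^m$, such that $Y_i$ forms a complete pair with $(Z_{i-1},Z_{i+1},R_i)$. We let $Y_{-1}$ and $Y_{2h+1}$ be empty tuples. The tuples $R_i$ serve only to make admissibility likely.

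Configurations exist. Indeed, choose $Y_1,Y_3,\dots$ in turn. Given $Y_{i-2}$, apply Claim~\ref{claim:moment} and~\eqref{eq:adm} with $S_1=U_{i-1}(Y_{i-2})$, $S_3=U_{i-1}$ and $S_2=S_4=U_{i+1}$. This yields an admissible $Y_i$ with $U_{i-1}(Y_{i-2},Y_i)\neq\emptyset$. All the tuples $Z_j$ and $R_i$ can then be filled in.

Choose a configuration uniformly at random, and set
\[ X_j=U_j(Y_{j-1},Y_{j+1})\ \text{ for even $j$},\qquad X_i=V_i(R_i)\ \text{ for odd $i$}. \]
Given all the $Y_i$ and $R_i$, the tuples $Z_j$ are independent, and $Z_j$ is uniform in $X_j^m$.

Fix an odd $i$, and condition on everything except $Y_i$ and $Z=(Z_{i-1},Z_{i+1},R_i)$. Then $(Y_i,Z)$ is a uniformly random complete pair for
\[ B=V_i,\qquad S_1=U_{i-1}(Y_{i-2}),\qquad S_2=U_{i+1}(Y_{i+2}),\qquad S_3=U_{i-1},\qquad S_4=U_{i+1}, \]
conditioned on $Y_i$ being admissible. Claim~\ref{claim:moment} applies, because $Y_{i-2}$ and $Y_{i+2}$ are admissible or empty. By~\eqref{eq:adm}, the conditioning on admissibility at most doubles probabilities.

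We have $X_i(Z_{i-1},Z_{i+1})=V_i(Z)$, and likewise after deleting one coordinate of $Z_{i-1}$ or $Z_{i+1}$. By Lemma~\ref{lem:kst} with $\theta=\rho$, the probability that $(Z_{i-1},Z_{i+1})$ is not $(\lambda,M)$-good for $X_i$ is therefore at most
\[ 2\left(\rho^b2^{5mb}+2m(\kappa/\lambda)^b\right)\leq(4m+2)2^{-20m}. \]
This probability is the expected proportion of tuples in $X_{i-1}^m\times X_{i+1}^m$ that are not good for $X_i$. So that proportion exceeds $2^{-10m}$ with probability at most $(4m+2)2^{-10m}\leq2^{-5m}$.

Furthermore, $X_{i-1}=S_1(Y_i)$ and $X_{i+1}=S_2(Y_i)$. For $j=i\pm1$, Claim~\ref{claim:moment} and Markov's inequality give
\[ \Pr[\,|X_j|<M\,]\leq\Pr[\,|X_j|<\rho|V_j|\,]\leq2\kappa^b\rho/\tau\leq2^{-5m}. \]
Since $(2h+1)2^{-5m}<1$, some configuration makes $X_0,\dots,X_{2h}$ a scaffold.
\end{proof}

Combining this with the embedding lemma gives a bound for all clustered graded digraphs.

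\begin{theorem}\label{thm:general}
Let $t$ and $m$ be integers with $10^4\leq t\leq m$. Let $D$ be a graded digraph with $n$ vertices, maximum degree $\Delta\leq2^m$ and at most $2^m$ layers. If the union of its even layers has an $m$-clustering, then $D$ is contained in every tournament of order at least
\[ 2^{101mt^3}\left(n+2^{(1+1000/t)\Delta}\right). \]
\end{theorem}

\begin{proof}
Adding empty layers if needed, denote the layers by $L_0,\dots,L_{2h}$ with $1\leq h\leq2^m$. The scaffold given by Lemma~\ref{lem:scaffold} satisfies $M\geq2^{20m}(n+\lambda^\Delta)$. By Lemma~\ref{lem:embed}, the underlying graph of $D$ embeds in $G$ with $L_i$ mapped into $V_i$. Every edge of $G$ between $V_i$ and $V_{i+1}$ is an arc from $V_i$ to $V_{i+1}$, so this is a copy of $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may treat the connected components of $D$ separately when numbering the layers. Shifting the layers of some components by one, we may assume that the even layers lie in one side of $Q_d$ and the odd layers in the other. There are then at most $d^2+1$ layers.

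The clustering of Lemma~\ref{lem:clustering} restricts to an $m$-clustering of the even layers, with $m=\lceil2d^{2/3}\log d\rceil$. Apply Theorem~\ref{thm:general} with $t=\lceil d^{1/12}\rceil$, $n\leq2^d$ and $\Delta\leq d$. Both $mt^3$ and $d/t$ are $O(d^{11/12}\log d)$, and the result follows.
\end{proof}

\end{document}
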